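\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQb}{\overline{\mathbb Q}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
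\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\rH}{\mathrm H}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\crys}{\mathrm{crys}}
\newcommand{\tube}{{]z[}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\supp}{supp}

\title{Andr\'e's $p$-adic periods in families: counting the exceptional fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ancona and Fr\u a\c til\u a conjectured that all algebraic relations between Andr\'e's $p$-adic periods are motivic. We bound the number of fibers at which this can fail, in a given degree, in an arbitrary smooth projective family. The rational points of height at most $H$ where the periods satisfy a relation not explained by monodromy lie on at most $(p\log H)^c$ subvarieties with smaller monodromy. No bound is imposed on the height of the relation. We deduce that the lifting question of Ancona and Fr\u a\c til\u a has a positive answer, in every codimension, for any given power of almost all hypersurfaces of odd dimension. The method also applies to $p$-adic logarithms and to complex periods.
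\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let $X$ be a smooth projective variety over a number field $K$, with good reduction $X_p$ at a place above $p$. Berthelot's comparison places the algebraic classes of $X_p$ inside $\rH^*_\dR(X/K)\otimes\bQb_p$. Ancona and Fr\u a\c til\u a \cite{AF} proposed to locate these classes through their coordinates, which they call Andr\'e's $p$-adic periods. Under a ramification condition, they conjecture that every algebraic relation between these numbers is motivic \cite[Conjecture 8.1]{AF}. Their starting point is the following.

\begin{question}[{\cite[Question 3.1]{AF}}]\label{q:lift}
If an algebraic class of $X_p$ lies in $\rH^*_\dR(X/K)$, is it the specialization of an algebraic class in characteristic zero?
\end{question}

A hypothetical relation can have arbitrarily large height. It can therefore be excluded neither by a computation to finite precision nor by counting points of bounded height on an analytic set. We show that, when $X$ moves in a family, such relations are nevertheless very rare.

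\subsection{From algebraic classes to horizontal sections}
In this introduction we work over $\bQ$. Let $\cX\to\cS$ be a smooth projective morphism, where $\cS$ is smooth and quasi-projective over $\bZ[1/N]$ with geometrically connected generic fiber $S$. Let $p\nmid N$.

For each $z\in\cS(\bF_p)$, consider the subspace of crystalline cohomology spanned by the algebraic classes of the geometric fiber at $z$. Choose a basis of it made of algebraic classes. These classes extend to horizontal sections of the Gauss--Manin connection on the residue class of $z$. Their values at a rational point $s$ of that class form the matrix $P(s)$ of Andr\'e's periods of $X_s$.

The connected algebraic monodromy group $G_{S,s}$ acts on $\rH^*_\dR(X_s)$. A polynomial relation satisfied by $P(s)$ is called \emph{unexpected} if it does not hold on the whole orbit $G_{S,s}\cdot P(s)$. When the monodromy is large, the other relations are motivic (Corollary~\ref{cor:motivic}). For example, if an algebraic class is a rational combination of the chosen ones and lies in $\rH^*_\dR(X_s/\bQ)$, then either it is invariant under $G_{S,s}$ or it gives an unexpected linear relation.

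\subsection{Main results}
\begin{theorem}\label{thm:intro}
For every $\delta\ge1$ there is a constant $c$ with the following property. Let $p\nmid N$ and $H\ge3$. Consider the points $s\in S(\bQ)\cap\cS(\bZ_p)$ of multiplicative height at most $H$ such that $P(s)$ satisfies an unexpected relation over $\bQ$ of degree at most $\delta$. They lie on subvarieties of $S$ of total degree at most $(p\log H)^c$, each having a smaller connected monodromy group than $S$.
\end{theorem}

If $S$ is a curve, there are thus at most $(p\log H)^c$ such points. This applies to the families of elliptic curves and to the hypergeometric values studied in \cite[\S5]{AF}; see Examples~\ref{ex:ell} and~\ref{ex:hyp}. The general statement is Theorem~\ref{thm:main}. It allows algebraic points and algebraic coefficients, and the bound is polynomial in their degrees.

We turn to Question~\ref{q:lift}. Fix an odd integer $n\ge1$, and integers $d\ge3$ and $k\ge1$. Let $X\subset\bP^{n+1}_\bQ$ be a hypersurface of degree $d$ whose primitive integral equation has smooth reduction $X_p$. We call $X$ \emph{generic at $p$} if the following two properties hold.
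\begin{enumerate}
\item[(a)] Every algebraic class on $(X_p\otimes\overline{\bF}_p)^k$ which lies in $\rH^*_\dR(X^k/\bQ)$ comes from an algebraic class on $X^k$.
\item[(b)] If $X_p$ is not supersingular, then for all $l$ and $a$, every class in $\rH^{2a}_\dR(X^l/\bQ)$ fixed by a power of $p^{-a}\mathrm{Frob}_p$ is algebraic.
\end{enumerate}
Property (a) answers Question~\ref{q:lift} for $X^k$. Property (b) is stronger: it treats all powers at once, and it does not assume that the class is algebraic modulo $p$.

\begin{theorem}\label{thm:hyp}\leavevmode
\begin{enumerate}
\item There is $\varepsilon>0$ such that all but a proportion $O(H^{-1/2})$ of the hypersurfaces of height at most $H$ are generic at every prime $p\le H^\varepsilon$ of smooth reduction.
\item Suppose $n\ge3$ and $d\ge5$. There are a constant $c$ and a proper Zariski closed set $Y$ of hypersurfaces, both independent of $p$ and $H\ge3$, with the following property. The hypersurfaces outside $Y$ of height at most $H$, which have smooth reduction at $p$ but are not generic at $p$, fall into at most $(p\log H)^c$ isomorphism classes over $\bQb$.
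\end{enumerate}
\end{theorem}

We do not prove the conjectures of \cite{AF} in full. The results do not say which fibers are exceptional. They concern relations of bounded degree over fields of bounded degree, so they do not give algebraic independence for any single fiber.

Here is the idea of the proof. After a Veronese embedding the periods form one horizontal section $y$, and a relation at $s$ is an algebraic covector $\xi$ which kills $y(s)$. Nothing arithmetic is known about $y$. However, the horizontal extension of $\xi$ is a vector of $G$-functions centered at $s$, and the height of $\xi$ does not affect the growth of its coefficients. We run a Schneider--Lang argument on these covectors, using all exceptional points together. They all kill the same section $y$, so their $j$-th powers span only a small part of the $j$-th symmetric power. This is what makes the auxiliary function small, and it is the only use we make of $y$.

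\subsection{Related work}
The method of Bombieri \cite{Bom} and Andr\'e \cite{An89} excludes relations of bounded degree between values of $G$-functions at points very close to the center of expansion. Andr\'e interpreted the $p$-adic values geometrically in \cite{An95}. The closest recent work is that of Baldi, Binyamini and Urbanik \cite[\S2.2]{BBU}. They exhibit many fibers of a family whose complex periods satisfy the period conjecture in a given degree. We use the same bounded-degree form of the conjecture. What is new here, to our knowledge, is the polylogarithmic bound on the exceptions over a base of any dimension, and its application to algebraic classes modulo $p$.

Theorem~\ref{thm:intro} has the shape of Wilkie's conjecture \cite{PW} and of Binyamini's counting theorem for foliations \cite{Bin}. The induction on dimension is taken from that subject. In those statements, and in the counting of algebraic relations in \cite{BHKS}, all the algebraic data have bounded height. Here only the point of the base does.

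The tools are classical. Schneider--Lang arguments for connections appear in \cite{An89,Gas}. The construction of a small auxiliary function by the box principle is due to Waldschmidt \cite{Wa81}. The bound for the denominators of a product of $G$-functions is a device of Shidlovsky, see \cite[Chapter I]{An89}. The Wronskian argument at several points follows Bertrand and Beukers \cite{BB}. Part (2) of Theorem~\ref{thm:hyp} uses a theorem of Baldi, Klingler and Ullmo \cite{BKU}.

\subsection{Organization of the paper}
In Section~\ref{s:statement} we state the counting theorem and reduce it to one subvariety and one residue class. Section~\ref{s:size} contains the arithmetic estimates and Section~\ref{s:zero} the geometric ones. The proof is completed in Section~\ref{s:proof}. We apply the theorem to Andr\'e's periods in Section~\ref{s:andre} and to hypersurfaces in Section~\ref{s:hyp}. Section~\ref{s:mixed} treats logarithms and complex periods.

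\section{Conventions}\label{s:conv}

\begin{enumerate}
\item \textbf{The base.} We fix a number field $K$, the ring $\cO=\cO_K[1/N]$, and a smooth quasi-projective $\cO$-scheme $\cS$. Its generic fiber $S$ is geometrically connected of dimension $m$. Degrees and the absolute logarithmic height $h$ refer to a fixed projective embedding. A \emph{subvariety} is closed, reduced, and irreducible over $K$.

\item \textbf{Local fields.} Let $B\ge2$. A \emph{local field of size at most $B$} is a finite extension $L$ of some $\bQ_p$, with a map $\cO\to\cO_L$, such that $[L:\bQ_p]$ and the cardinality $q$ of the residue field are at most $B$. We normalize $|p|=1/p$. The absolute value $\rho$ of a uniformizer then satisfies $1/B\le\rho\le2^{-1/B}$. We take $\bQb$ inside $\overline L$ and put
\[S_L(B)=\{s\in\cS(\cO_L)\cap S(\bQb) : [K(s):K]\le B,\ h(s)\le B\}.\]
This set is finite. For $z\in\cS(\bF_q)$, the residue class $\tube$ is an open unit polydisc over $L$.

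\item \textbf{Charts.} A \emph{chart} is an affine open $\cU\subset\cS$ with a closed embedding $(x_1,\dots,x_n)$ into $\bA^n_\cO$ such that $x_1,\dots,x_m$ are \'etale coordinates. Its generic fiber is $U$. We write $\nabla^\alpha$ for iterated derivatives in $x_1,\dots,x_m$, and $d_i=\operatorname{lcm}(1,\dots,i)$, with $d_0=1$.

\item \textbf{Monodromy.} A \emph{connection} is a vector bundle $\cV$ on $S$ with an integrable connection. Let $s$ be a smooth $\bQb$-point of a subvariety $Z$, and restrict $\cV$ to the geometric component of $Z^{\rm sm}$ through $s$. We denote by $G_{Z,s}\subset\GL(\cV_s)$ the identity component of the differential Galois group of this restriction. It is defined over $K(s)$. It stabilizes the fiber of every subconnection of $\Sym^j\cV|_{Z^{\rm sm}}$. If $\cV$ has regular singularities, as in all our examples, it is the connected algebraic monodromy group.

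\item \textbf{Constants.} The exponents $c,c_0,c_1,\dots$, and those written $O(1)$, depend only on $\cS$, the connection, the charts and the degree $\delta$. They do not depend on $B$, on $L$, or on any horizontal section.
\end{enumerate}

\section{The counting theorem}\label{s:statement}

In this section we isolate the two properties of Gauss--Manin connections that we need, and we state the main theorem.

\begin{definition}\label{def:adm}
A connection $\cV$ is \emph{admissible} if the following hold.
\begin{enumerate}
\item For every $L$ and $z$, it has a basis of horizontal sections on $\tube$.
\item The scheme $\cS$ is covered by charts $\cU$, each with integers $N',\theta$ such that, for every $e\in\cV(U)$, the sections $d_{|\alpha|}^{\,\theta}\nabla^\alpha e/\alpha!$ lie in a finitely generated $\cO(\cU)[1/N']$-submodule of $\cV(U)$.
\end{enumerate}
A \emph{system of periods} $P$ over $L$ is the choice, for every $z\in\cS(\bF_q)$, of a horizontal section $y_z$ on $\tube$ defined over $L$. For $s\in\tube$ we put $P(s)=y_z(s)$.
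\end{definition}

By the Leibniz rule, these conditions on a given family of charts are stable under direct sums and tensor products.

\begin{proposition}\label{prop:GM}
If $\cX\to\cS$ is smooth and projective, then $\cH=\rH^i_\dR(X/S)$ is admissible, for any choice of charts.
\end{proposition}

\begin{proof}
This is well known. Condition (1) holds because $\cH$ is a convergent isocrystal. Its horizontal sections on $\tube$ are the crystalline cohomology of $X_z$ with scalars extended to $L$, and evaluation at $s$ is the comparison isomorphism \cite[\S2]{BO}, \cite[\S3]{Ogu}.

For (2), choose $N'$ so that the primes $\ell\nmid N'$ are unramified in $K$, and so that de Rham cohomology over $\cU[1/N']$ is locally free and commutes with base change. Let $\theta$ be the relative dimension. We claim that $d_{|\alpha|}^{\,\theta}\nabla^\alpha/\alpha!$ preserves the de Rham lattice. Since $\cU$ is smooth, it suffices to check this at the points with values in $W(\overline{\bF}_\ell)$, for $\ell\nmid N'$.

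Let $t$ be the \'etale coordinates centered at such a point. Let $\Phi(t)$ be the matrix of Frobenius for the lift $t\mapsto t^\ell$. Both $\Phi$ and $\ell^\theta\Phi^{-1}$ are integral, by Poincar\'e duality. The solution matrix $Y$ with $Y(0)=1$ satisfies
\[Y(t)^{-1}=\Phi(0)\,Y^\sigma(t^\ell)^{-1}\,\Phi(t)^{-1}.\]
The Taylor coefficients of $Y^{-1}$ are the values of the $\nabla^\alpha/\alpha!$. Those of degree less than $\ell$ are integral. By induction on $a$, those of degree less than $\ell^{a+1}$ have denominator dividing $\ell^{a\theta}$. This proves the claim.
\end{proof}

\begin{definition}
Let $P$ be a system of periods of $\cH$, and let $s\in S_L(B)$. A \emph{$(\delta,B)$-relation at $s$} is a polynomial function on $\cH_s$ of degree at most $\delta$, defined over an extension of $K(s)$ of degree at most $B$, which vanishes at $P(s)$. The point $s$ is \emph{exceptional} if some $(\delta,B)$-relation at $s$ does not vanish on $G_{S,s}\cdot P(s)$.
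\end{definition}

\begin{theorem}\label{thm:main}
Let $\cH$ be an admissible connection and let $\delta\ge1$. There is a constant $c$ with the following property. Let $B\ge2$, let $L$ have size at most $B$, and let $P$ be a system of periods over $L$. Then there is a set $\cZ$ of subvarieties of $S$, of total degree at most $B^c$, such that every $s\in S_L(B)$ is a smooth point of some $Z\in\cZ$ for which all $(\delta,B)$-relations at $s$ vanish on $G_{Z,s}\cdot P(s)$.

In particular, the exceptional points lie on subvarieties of total degree at most $B^c$ whose connected monodromy group is smaller than that of $S$.
\end{theorem}

Replace $\cH$ by $\cV=\bigoplus_{i\le\delta}\cH^{\otimes i}$ and $y_z$ by $(y_z^{\otimes i})_{i\le\delta}$. The relations become linear forms, so it is enough to treat those. We write $r$ for the rank of $\cV$.

We may also work on a single chart. Indeed, a point of $\cS(\cO_L)$ lies in any chart containing its reduction, and changing the embedding only replaces $B$ by $B^{O(1)}$. From now until the end of Section~\ref{s:proof} we assume $\cS=\cU\subset\bA^n_\cO$.

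\begin{definition}
Let $Z\subset U$ be a subvariety. A subset of $Z(\bQb)$ is \emph{$\omega$-thin} if it lies in the zero set of a polynomial in $K[x_1,\dots,x_n]$ of degree at most $\omega$ which is not identically zero on $Z$.

Fix $z$ and $y=y_z$. A \emph{bad pair} for $Z$ is a pair $(s,\xi)$ as follows. The point $s\in S_L(B)\cap\tube$ is a smooth point of $Z$. The covector $\xi\in\cV_s^\vee$ is defined over an extension of $K(s)$ of degree at most $B$. It kills $y(s)$ but does not kill $G_{Z,s}\cdot y(s)$.
\end{definition}

The union of an $\omega$-thin set and an $\omega'$-thin set is $(\omega+\omega')$-thin.

\begin{proposition}\label{prop:key}
There is a constant $c_0$ such that, for every subvariety $Z$ of positive dimension and degree at most $B$, the set $\Sigma$ of points occurring in bad pairs is $B^{c_0}$-thin.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Proposition~\ref{prop:key}]
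Recall that a subvariety of degree $\Delta$ is cut out by polynomials of degree at most $\Delta$, scheme-theoretically at its smooth points \cite[proof of Theorem 1]{Mum}. A Jacobian minor then shows that its singular locus is $n\Delta$-thin.

We construct sets $\cZ_\mu$ of subvarieties of dimension $\mu$ and total degree $B^{O(1)}$, starting from $\cZ_m=\{U\}$. Let $Z\in\cZ_\mu$ with $\mu\ge1$. Apply Proposition~\ref{prop:key}, with $B^{O(1)}$ in place of $B$, to each of the at most $q^n$ residue classes. The singular points of $Z$ and the points of its bad pairs together lie in a hypersurface section of $Z$ of degree $B^{O(1)}$. Let $\cZ_{\mu-1}$ be the set of irreducible components of these sections. Its total degree is $B^{O(1)}$ by B\'ezout's theorem.

Put $\cZ=\bigcup_\mu\cZ_\mu$. Given $s$, take $Z\in\cZ$ of smallest dimension containing $s$. If $\dim Z>0$, then $s$ is smooth on $Z$ and occurs in no bad pair. If $\dim Z=0$, then $G_{Z,s}$ is trivial. In both cases $Z$ has the required property.
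\end{proof}

\section{Heights of Taylor coefficients}\label{s:size}

Throughout this section and the next two, $Z\subset U$ is a subvariety of dimension $\mu\ge1$ and degree $\Delta\le B$. We fix $s_0\in\cU(\cO_L)$ reducing to $z$, and we let $D\subset\tube$ be the closed polydisc of center $s_0$ and radius $\rho$. It contains all the $L$-points of $\tube$.

For $\xi\in\cV_s^\vee$, we write $\tilde\xi$ for the horizontal section of $\cV^\vee$ with value $\xi$ at $s$. A section $F$ of $\Sym^j\cV$ is a homogeneous polynomial on $\cV^\vee$. We denote by $F(\tilde\xi)$ its value on $\tilde\xi$, restricted to the germ of $Z$ at $s$.

\begin{lemma}\label{lem:size}
There is a constant $c_1$ with the following property. Suppose that the points of $Z$ of degree and height at most $B$ do not form a $B$-thin set. Let $(s,\xi)$ be a bad pair. Then some $\mu$ of the functions $x_i-x_i(s)$ form local coordinates $t$ on $Z$ at $s$ such that the following hold.
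\begin{enumerate}
\item The parametrization of $Z$ by $t$ converges $p$-adically for $|t|\le\exp(-B^{c_1})$, and it maps this polydisc into $Z\cap D$.
\item Fix $j\ge1$ and $e_1,\dots,e_R\in\Sym^j\cV(U)$, and let $k$ be large enough. Let $F=\sum f_ie_i$, where the $f_i\in\bZ[x_1,\dots,x_n]$ have degree at most $k$ and coefficients of absolute value at most $2^k$. Write $F(\tilde\xi)=\sum a_\beta t^\beta$. Then $a_\beta\in K(s,\xi)$ and
\[h(a_\beta)\le B^{c_1}(1+\log j)\,k\qquad\text{for }|\beta|<k.\]
\end{enumerate}
\end{lemma}

The threshold for $k$ depends on all the data, including $\xi$. The constant $c_1$ does not.

\begin{proof}
We first find equations of small height for $Z$. By assumption, a polynomial over $K$ of degree at most $\Delta$ vanishes on $Z$ as soon as it vanishes at the points of $Z$ of degree and height at most $B$. At most $(\Delta+1)^n$ of these points are needed. Vanishing at one of them is expressed by $B^{O(1)}$ linear equations over $K$ of height $B^{O(1)}$: multiply by the monomials of degree at most $B$ and take traces to $K$. By Cramer's rule, the equations of $Z$ of degree at most $\Delta$ have a basis of height $B^{O(1)}$. Choose $n-\mu$ of them, $g_1,\dots,g_{n-\mu}$, with a nonzero Jacobian minor $\mathfrak d$ at $s$. Let $t$ be the coordinates not involved in this minor.

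Put $E=K(s,\xi)$. Consider the coordinates of $s$, the coefficients of the $g_i$, and $\mathfrak d^{-1}$. Call a place $w$ of $E$ \emph{good} if it is finite, if all these numbers are $w$-integral, and if $w$ does not divide a suitable multiple of $NN'$ depending only on $\cV$ and the chart. For good $w$ put $A_w=1$. For the other places let $A_w$ be the maximum of the absolute values of these numbers and of the residue characteristic, the latter being replaced by $2$ at infinity. With the usual weights $n_w=[E_w:\bQ_w]/[E:\bQ]$, we have
\begin{equation}\label{eq:Aw}
\sum_w n_w\log A_w\le B^{O(1)},
\end{equation}
because we are dealing with $B^{O(1)}$ numbers of degree and height $B^{O(1)}$.

Suppose $w$ is not good. Express $\nabla$ by polynomials in a fixed finite set of generators of $\cV(U)$. The method of majorants shows that, for every $e\in\cV(U)$, the series $\langle e,\tilde\xi\rangle$ converges and is bounded on the polydisc of radius $A_w^{-O(1)}$ around $s$. By the implicit function theorem, the parametrization of $Z$ converges for $|t|_w\le A_w^{-O(\Delta)}$ and satisfies $|x_i-x_i(s)|_w\le1$ there. Shrinking the radius of $t$ by some factor shrinks the image by the same factor. Hence there is a radius $r_w=A_w^{-B^{O(1)}}$ such that every $e(\tilde\xi)$ is bounded for $|t|_w\le r_w$. On this polydisc $|f_i|_w\le A_w^{O(k)}$. Cauchy's inequalities give
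\begin{equation}\label{eq:bad}
|a_\beta|_w\le C_w\,A_w^{B^{O(1)}k}\qquad(|\beta|<k),
\end{equation}
with $C_w$ independent of $k$.

Suppose $w$ is good. Then the parametrization has integral coefficients. By Definition~\ref{def:adm}(2), for $e\in\cV(U)$ the coefficients of degree $i$ of $e(\tilde\xi)$ are bounded by a constant times $|d_i|_w^{-\theta}$. The constant is $1$ for almost all $w$. If $i_1\ge\dots\ge i_j$ have sum less than $k$, then $i_l\le k/l$. So $d_{i_1}\cdots d_{i_j}$ divides
\[\Lambda=\prod_{l\le j}d_{\lfloor k/l\rfloor},\qquad\text{and}\qquad\log\Lambda\le2k(1+\log j)\]
by Chebyshev's estimate. Each $e_i$ is a sum of products of $j$ sections of $\cV$. Therefore
\begin{equation}\label{eq:good}
|a_\beta|_w\le C_w|\Lambda|_w^{-\theta}\qquad(|\beta|<k),
\end{equation}
with $C_w$ independent of $k$ and equal to $1$ for almost all $w$.

Part (2) follows from \eqref{eq:Aw}, \eqref{eq:bad} and \eqref{eq:good}. For (1), take the place $w$ induced by $\overline L$. We have $\log A_w\le B^{O(1)}$ by \eqref{eq:Aw}. It remains to shrink the radius by the factor $\rho\ge1/B$.
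\end{proof}

\section{A zero estimate and a rank estimate}\label{s:zero}

In this section $\Pi$ is a nonempty finite set of bad pairs. We attach to it a quotient of $\Sym^j\cV$, and we compare the rank of this quotient with the dimension spanned by the $j$-th powers of the covectors.

\begin{definition}
The \emph{support} $\supp(F)$ of $F\in\Sym^j\cV\otimes K(Z)$ is the set of points $s$ such that the germ $F(\tilde\xi)$ is not identically zero for some $(s,\xi)\in\Pi$.
\end{definition}

The elements with empty support form a $K(Z)$-subspace stable under $\nabla$. In characteristic zero, a coherent sheaf with connection on a smooth variety is locally free. So this subspace is the generic fiber of a subconnection $\cK_j\subset\Sym^j\cV|_{Z^{\rm sm}}$ with locally free quotient $\cE_j$. Let $R_j$ be the rank of $\cE_j$. We choose sections $e_1,\dots,e_{R_j}\in\Sym^j\cV(U)$ which form a basis of its generic fiber.

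We shall use the following theorem of Waldschmidt and Skoda \cite[\S7.5]{Wa79}. If a nonzero polynomial of degree $b$ in $\mu$ variables vanishes to order at least $T$ on a finite subset of $\bC^\mu$, then some nonzero polynomial of degree at most $\mu b/T$ vanishes on that subset.

\begin{lemma}\label{lem:zero}
Fix $j$ and let $k$ be large enough. Let $F=\sum f_ie_i$, where the $f_i\in K[x_1,\dots,x_n]$ have degree at most $k$ and do not all vanish on $Z$. Suppose that $F(\tilde\xi)$ vanishes to order at least $k$ at $s$ for all $(s,\xi)\in\Pi$. Then $\supp(F)$ is nonempty and $\mu\Delta R_j$-thin.
\end{lemma}

\begin{proof}
The support is nonempty because $F$ is nonzero in $\cE_j$. Let $\cE_F\subset\cE_j$ be the subconnection generated by $F$, and let $\nu\le R_j$ be its rank. Fix derivations of $K[Z]$ which span the derivations of $K(Z)$. There are iterated derivatives $F_1,\dots,F_\nu$ of $F$, of order less than $\nu$, which form a basis of the generic fiber of $\cE_F$.

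Let $s\in\supp(F)$, and take $(s,\xi)\in\Pi$ with $F(\tilde\xi)\ne0$. Evaluation on $\tilde\xi$ is a nonzero horizontal section of $\cE_F^\vee$ near $s$. It therefore does not vanish at $s$, and it is part of a local basis. Each $F_l(\tilde\xi)$ vanishes at $s$ to order at least $k-R_j$. Hence so does $F_1\wedge\dots\wedge F_\nu$.

Take a nonzero coordinate of this wedge product in the basis given by the $e_i$. It is a sum of products of $\nu$ derivatives of the $f_i$, with coefficients in a finite set of rational functions independent of $k$. Multiply it by a fixed nonzero element of $K[Z]$ which clears these denominators and the poles of the dual basis at the points of $\Pi$. We obtain a polynomial $w$ over $K$ which is nonzero on $Z$. Its degree is at most $R_jk+C$ with $C$ independent of $k$, and it vanishes on $Z$ to order at least $k-R_j$ at each point of $\supp(F)$.

Let $\pi\colon Z\to\bA^\mu$ be a general linear projection over $K$. It is finite of degree $\Delta$, its center misses the closure of $Z$, and it is \'etale at the points of $\Pi$. The norm of $w$ is then a nonzero polynomial over $K$ of degree at most $\Delta(R_jk+C)$. It vanishes to order at least $k-R_j$ on $\pi(\supp F)$, and hence on all conjugates of this set over $K$. By the theorem above, some nonzero polynomial of degree at most
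\[\mu\Delta\,\frac{R_jk+C}{k-R_j}<\mu\Delta R_j+1\]
vanishes on this Galois stable set. It can be taken over $K$, and we pull it back to $Z$.
\end{proof}

\begin{lemma}\label{lem:comp}
Over any finite extension of $L$, the affinoid $Z\cap D$ has at most $\Delta$ irreducible components.
\end{lemma}

\begin{proof}
We are free to enlarge the extension. Let $\cO'$ be its ring of integers. After an affine change of coordinates, $Z\cap D$ is the intersection of $Z$ with the closed unit polydisc of $\bA^n$. Let $A$ be the image of $\cO'[x_1,\dots,x_n]$ in the ring of functions on $Z$. Let $\hat A$ be its $p$-adic completion and $\bar A$ its reduction. Then $\hat A[1/p]$ is the ring of $Z\cap D$.

The polynomials of degree at most $k$ span a free submodule of $A$ of rank $(\Delta+o(1))k^\mu/\mu!$. They span a space of at most this dimension in $\bar A$. By Noether normalization, after enlarging $\cO'$, there are $\mu$ linear forms $u_1,\dots,u_\mu$ such that $\bar A$ is finite over the polynomial ring in these forms. The dimension bound shows that its generic rank is at most $\Delta$. By Nakayama's lemma, $\hat A$ is finite over $\cO'\langle u_1,\dots,u_\mu\rangle$, of generic rank at most $\Delta$. Every irreducible component of $Z\cap D$ has dimension $\mu$, so it contributes at least one to this rank.
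\end{proof}

Let $W$ be the $L$-vector space of horizontal sections of $\cV$ on $\tube$. It has dimension $r$ and contains $y$. We view each $\tilde\xi$ as an element of $W^\vee_{\overline L}$, and we write $\tilde\xi^{\,j}$ for the evaluation map on $\Sym^jW_{\overline L}$. Let $Q_j$ be the span of the $\tilde\xi^{\,j}$ for $(s,\xi)\in\Pi$.

\begin{lemma}\label{lem:rank}
For every integer $J\ge1$ there is $j$ with $1\le j\le J$ such that
\[\dim Q_j\le\frac{r\log(J+1)}{J}\,\Delta R_j.\]
\end{lemma}

\begin{proof}
For $(s,\xi)\in\Pi$, transport the orbit $G_{Z,s}\cdot\xi$ to $W^\vee_{\overline L}$. It is irreducible, so the homogeneous polynomials vanishing on it generate a prime ideal of $\Sym W_{\overline L}$. This ideal does not contain $y$, because the pair is bad. Let $A=\bigoplus A_j$ be the quotient of $\Sym W_{\overline L}$ by the intersection of these ideals, and put $a_j=\dim A_j$. Then $y$ is not a zero divisor in $A$. Each $\tilde\xi^{\,j}$ factors through $A_j/yA_{j-1}$, so
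\[\dim Q_j\le a_j-a_{j-1}.\]
We have $a_0=1$ and $a_J\le(J+1)^r$. Hence for some $j\le J$,
\[\frac{a_j-a_{j-1}}{a_j}\le\log\frac{a_j}{a_{j-1}}\le\frac{r\log(J+1)}J.\]

It remains to prove that $a_j\le\Delta R_j$. For a point $s$ of $\Pi$, let $N_s\subset(\Sym^jW)^\vee$ be the annihilator of the fiber of $\cK_j$ at $s$. It has dimension $R_j$. After extending scalars, it contains the $j$-th powers of all elements of $G_{Z,s}\cdot\xi$, for every $(s,\xi)\in\Pi$. Thus $a_j\le\dim\sum_sN_s$.

Let $\psi\in N_s$, and let $F$ be a regular section of $\Sym^j\cV$ on $Z$ which lies in $\cK_j$ over $Z^{\rm sm}$. Since $\psi$ is horizontal and $\cK_j$ is a subconnection, the analytic function $\langle\psi,F\rangle$ on $Z\cap D$ vanishes near $s$. It therefore vanishes on the irreducible component through $s$. As $Z$ is affine, such sections $F$ generate $\cK_j$ at every smooth point. So $N_s$ depends only on the irreducible component of $Z\cap D$ containing $s$. We conclude by Lemma~\ref{lem:comp}.
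\end{proof}

\section{The auxiliary section}\label{s:proof}

We can now prove Proposition~\ref{prop:key}. The parameters $\lambda$ and $J$ below are polynomial in $B$. The degree $k$ tends to infinity after everything else has been fixed, which is why the heights of the relations play no role.

\begin{proof}[Proof of Proposition~\ref{prop:key}]
\emph{Step 1: parameters.} Put $\lambda=\lceil B^{c_2}\rceil$ and $J=\lambda^{m+4}$. If $c_2$ is a large enough constant, then for all $B\ge2$,
\begin{align}
\frac{r\log(J+1)}J\,B^2\lambda^{m+1}&<1,\label{eq:p1}\\
\frac{\lambda\log2}{2B}&>B^{c_1}+[K:\bQ]\,B^{c_1+2}(1+\log J).\label{eq:p2}
\end{align}
Put $R=(J+1)^r$ and $\omega=mBR$. Choose $c_0$ so that $B^{c_0}\ge JR\omega$ for all $B\ge2$. We suppose that $\Sigma$ is not $B^{c_0}$-thin, and we seek a contradiction. In particular, Lemma~\ref{lem:size} applies.

\emph{Step 2: choice of $\Pi$.} For each $s\in\Sigma$ choose a bad pair $(s,\xi)$. Let $\Pi$ consist of these pairs and their conjugates under $\Gal(\overline L/L)$. The conjugates are again bad pairs above $s$, because $s$ and $y$ are defined over $L$.

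Suppose that, for some $j$ with $1\le j\le J$, an element of $\Sym^j\cV\otimes K(Z)$ has nonempty $\omega$-thin support. Remove from $\Pi$ all pairs above this support. The integer $R_1+\dots+R_J\le JR$ then decreases strictly, so the process stops after at most $JR$ steps. The removed points form a $JR\omega$-thin set. Hence $\Pi$ is still nonempty. It is still stable under $\Gal(\overline L/L)$, and now
\begin{equation}\label{eq:nothin}
\text{for }1\le j\le J,\text{ no nonempty support is }\omega\text{-thin}.
\end{equation}

Let $j\le J$ be given by Lemma~\ref{lem:rank}. The space $Q_j$ is Galois stable, so it has a basis $\psi_1,\dots,\psi_{R'}$ defined over $L$. Since $\Delta$ and $\log q$ are at most $B$, inequality \eqref{eq:p1} gives
\begin{equation}\label{eq:count}
R'\lambda^{\mu+1}\log q<R_j.
\end{equation}

\emph{Step 3: a small section.} Let $k$ be a large even integer. Let $\chi(k)$ be the dimension of the space of polynomial functions of degree at most $k$ on $Z$. Choose a basis of this space made of monomials. Consider the sections $F=\sum_{i\le R_j}f_ie_i$, where each $f_i$ is a combination of these monomials with coefficients in $\{0,\dots,2^k-1\}$. There are $2^{kR_j\chi(k)}$ of them.

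The functions $\langle\psi_l,F\rangle$ are power series over $L$ in the $x_i-x_i(s_0)$, $i\le m$. On the closed polydisc of radius $\rho^{1/2}$ they are bounded by a constant $C$ independent of $k$, because $|f_i|\le1$ on $\tube$. Truncate them in degree $\lambda k$. On $D$ this causes an error of at most $C\rho^{\lambda k/2}$.

The truncations restrict to polynomial functions of degree at most $\lambda k$ on $Z_L$. Such functions form an $L$-vector space of dimension $\chi(\lambda k)$, which we endow with the supremum seminorm on $Z\cap D$. Its ball of radius $C$ is a union of at most $q^{\lambda k\chi(\lambda k)/2}$ balls of radius $C\rho^{\lambda k/2}$. As $k\to\infty$, the ratio $\chi(\lambda k)/\chi(k)$ tends to $\lambda^\mu$. By \eqref{eq:count}, for large $k$,
\[q^{R'\lambda k\chi(\lambda k)/2}<2^{kR_j\chi(k)}.\]
So two of our sections have all $R'$ truncations in the same small balls. Let $F$ be their difference. It is nonzero in $\cE_j$, its coefficients are integers of absolute value at most $2^k$, and
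\[\sup_{Z\cap D}|\langle\psi_l,F\rangle|\le C\rho^{\lambda k/2}\qquad(1\le l\le R').\]

\emph{Step 4: vanishing.} Let $(s,\xi)\in\Pi$, and write $F(\tilde\xi)=\sum a_\beta t^\beta$ as in Lemma~\ref{lem:size}. The functional $\tilde\xi^{\,j}$ is a fixed linear combination of the $\psi_l$. Use Lemma~\ref{lem:size}(1), Cauchy's inequalities, and $\rho\le2^{-1/B}$. For $|\beta|<k$ we get
\[\log|a_\beta|\le-\frac{\lambda k\log2}{2B}+B^{c_1}k+C',\]
with $C'$ independent of $k$. If $a_\beta\ne0$, Liouville's inequality and Lemma~\ref{lem:size}(2) give
\[\log|a_\beta|\ge-[K:\bQ]\,B^2\cdot B^{c_1}(1+\log J)\,k.\]
By \eqref{eq:p2} these bounds are incompatible for large $k$. As $\Pi$ is finite, for large $k$ every germ $F(\tilde\xi)$ vanishes to order at least $k$.

By Lemma~\ref{lem:zero}, the support of $F$ is nonempty and $\omega$-thin. This contradicts \eqref{eq:nothin}.
\end{proof}

\section{The $p$-adic period conjecture in bounded degree}\label{s:andre}

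We now apply Theorem~\ref{thm:main} to algebraic classes. Let $\cX\to\cS$ be smooth and projective. Algebraic classes have rational coefficients and are taken on geometric fibers.

\begin{lemma}\label{lem:field}
There is an integer $f$, depending only on the family, such that for all $L$ and $z$, the horizontal section given by an algebraic class on the fiber at $z$ is defined over the unramified extension of $L$ of degree $f$.
\end{lemma}

\begin{proof}
Let $\varphi$ be the linear Frobenius of $X_z$. On algebraic classes of codimension $a$, a generator of $\Gal(\overline{\bF}_q/\bF_q)$ acts as $q^{-a}\varphi$, and each class has a finite orbit. The characteristic polynomial of $\varphi$ has rational coefficients \cite{KM}. So the roots of unity among the eigenvalues of $q^{-a}\varphi$ have order bounded in terms of the Betti numbers. We take for $f$ a common multiple of the possible orders.
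\end{proof}

This extension has size $B^{O(1)}$. Theorem~\ref{thm:main} therefore applies to any system of periods made of algebraic classes.

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
Let $b$ be the rank of $\rH^*_\dR(X/S)$, and let $\cH$ be the sum of $b$ copies of this connection. The chosen algebraic classes, completed by zeros, form a system of periods of $\cH$. Apply Theorem~\ref{thm:main} with $B=\max(p,\log H)$.
\end{proof}

To compare with \cite{AF}, let $M_s$ be a fixed direct sum of tensor products of Tate twists of the motives $\mathfrak h^i(X_s)$. We allow several families over $\cS$. Assume the standing hypothesis of \cite{AF}, namely that homological and numerical equivalence agree on the motives involved. Let $P(s)$ be the period matrix of $M_s$, with respect to a $\bQ$-basis of algebraic classes modulo $p$ and a $K(s)$-basis of the de Rham realization. The exceptional points for this system are bounded by Theorem~\ref{thm:main}. We write $G_\dR(M_s)$ and $G_\crys(M_s)$ for the two motivic Galois groups, acting on the de Rham realization tensored with $\bQb_p$.

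\begin{corollary}\label{cor:motivic}
Let $s\in S_L(B)$ be a point which is not exceptional.
\begin{enumerate}
\item An algebraic class modulo $p$ whose de Rham realization is defined over an extension of $K(s)$ of degree at most $B$ is fixed by $G_{S,s}$.
\item Suppose that $G_\dR(M_s)\subset G_{S,s}\cdot G_\crys(M_s)$. Then every $(\delta,B)$-relation between the entries of $P(s)$ holds between the corresponding motivic periods, as \cite[Conjecture 8.1]{AF} predicts.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) The class is $\gamma=P(s)v$ for a rational vector $v$. The coordinates of $Pv-\gamma$ are $(1,B)$-relations. They vanish at $gP(s)$ for $g\in G_{S,s}$, so $g\gamma=\gamma$.

(2) The motivic periods are functions on a homogeneous space under $G_\dR(M_s)$ \cite[\S6]{AF}. Their values at the translate by $g$ of the Berthelot point are the entries of $gP(s)$. The group $G_\crys(M_s)$ fixes $P(s)$, so all these matrices lie in $G_{S,s}\cdot P(s)$.
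\end{proof}

\begin{example}\label{ex:ell}
Let $E_s$ be a non-isotrivial family of elliptic curves over a curve, and let $M_s=\End(\mathfrak h^1(E_s))$. Then $G_{S,s}=\PGL(2)$ contains $G_\dR(M_s)$. So for all but $B^c$ points of $S_L(B)$, all $(\delta,B)$-relations between the periods of $M_s$ are motivic. This covers both the ordinary and the supersingular case of \cite[Example 5.14]{AF}.
\end{example}

\begin{example}\label{ex:hyp}
Let $E_s$ be the Legendre family, and let $E$ be a CM fiber with ordinary reduction. For $s$ in the residue class of that fiber, put $M_s=\Hom(\mathfrak h^1(E),\mathfrak h^1(E_s))$. Its periods are the hypergeometric values of \cite[Example 5.16]{AF}. Let $T$ be the CM torus of $E$. The elements of $G_\dR(M_s)$ come from pairs $(t,g)\in T\times\GL(2)$ with $\det t=\det g$. We have $(t,g)=(1,gt^{-1})(t,t)$. The first factor lies in $G_{S,s}=\SL(2)$ and the second in $G_\crys(M_s)$. The conclusion of Example~\ref{ex:ell} therefore holds here too.
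\end{example}

\section{Algebraic classes on powers of hypersurfaces}\label{s:hyp}

In this section we prove Theorem~\ref{thm:hyp}, without assuming that homological and numerical equivalence agree. We return to the notation of that theorem, so $n$ is odd and $d\ge3$.

Let $\cS\subset\bP^m_\bZ$ be the space of smooth hypersurfaces of degree $d$ in $\bP^{n+1}$. Put $V=\rH^n_\dR(X_s)$. The group $G=G_{S,s}$ is the whole of $\Sp(V)$ \cite[\S4.4]{Del}, \cite{Bea}. Call a class on $X_s^l$ \emph{tautological} if it is a product of pullbacks of the hyperplane class and of the diagonal of $X_s^2$. By the first fundamental theorem of invariant theory, the tautological classes span the $G$-invariants of $\rH^*_\dR(X_s^l)$.

We define a system of periods as follows. Let $b$ be the rank of $\rH^*_\dR(X_s^k)$. For each $z$, let $A$ be the span of the algebraic classes in the crystalline cohomology of the $k$-th power of the fiber at $z$. Choose a basis $\beta_1,\dots,\beta_e$ of $A$ made of algebraic classes.

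Let $\varphi$ be the linear Frobenius, and put $\varphi_0=q^{-n}\varphi^2\in\Sp(V\otimes L)$. If $X_z$ is not supersingular, then $\varphi_0$ has infinite order. In that case choose $u\ne0$ in the Lie algebra of the Zariski closure of the group it generates. Otherwise put $u=0$. We set
\[y_z=(\beta_1,\dots,\beta_e,0,\dots,0;u),\]
a horizontal section of $\rH^*_\dR(X^k/S)^{\oplus b}\oplus\End\rH^n_\dR(X/S)$. Finally we take $\delta=b$.

\begin{proposition}\label{prop:hyp}
Let $s\in S_L(B)$ be a point which is not exceptional. Let $\gamma$ be a de Rham class on a power of $X_s$, defined over an extension of $K(s)$ of degree at most $B$. Then $\gamma$ is $G$-invariant in each of the following cases.
\begin{enumerate}
\item[(a)] The class $\gamma$ lives on $X_s^k$ and is algebraic modulo $p$.
\item[(b)] The fiber $X_z$ is not supersingular, and $\gamma\in\rH^{2a}_\dR(X_s^l)$ is fixed by a power of $q^{-a}\varphi$.
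\end{enumerate}
\end{proposition}

\begin{proof}
(a) We have $\gamma\wedge\beta_1\wedge\dots\wedge\beta_e=0$, and the intersection numbers $\langle\gamma,\beta_i\rangle$ are rational. These are $(\delta,B)$-relations satisfied by the $\beta_i$, so they hold on the $G$-orbit. The first gives $g\gamma\in A$ for all $g\in G$. The others give $g\gamma-\gamma\in A^\perp$. Thus the $G$-module $I$ spanned by the $g\gamma-\gamma$ lies in $A\cap A^\perp$.

The algebra $\End_G\rH^*_\dR(X_s^k)$ is spanned by tautological correspondences. These and their transposes preserve $A$, so they preserve $A\cap A^\perp$. Hence $A\cap A^\perp$ contains every isotypic component that meets $I$ nontrivially. All representations of $\Sp(V)$ are self-dual, so the Poincar\'e pairing is nondegenerate on each isotypic component. But it vanishes on $A\cap A^\perp$. We conclude that $I=0$.

(b) The element $\varphi_0$ acts on $\rH^{2a}_\dR(X_s^l)\otimes L$ as $q^{-2a}\varphi^2$. A power of it fixes $\gamma$, so $u\gamma=0$. This is a system of $(1,B)$-relations satisfied by $u$, whatever the value of $l$. Hence all $G$-conjugates of $u$ kill $\gamma$. They span $\Lie G$, because this Lie algebra is simple.
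\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
Take $K=\bQ$ and $L=\bQ_p$. A $G$-invariant class in $\rH^*_\dR(X^l/\bQ)$ is a rational combination of tautological classes. By Proposition~\ref{prop:hyp}, a hypersurface which is not exceptional is generic at $p$.

(1) Take $B=H^\varepsilon$ with $H$ large. By Theorem~\ref{thm:main}, the exceptional points for all primes $p\le B$ lie on a hypersurface of $\bP^m$ of degree at most $B^{c+1}$. It has $O(B^{c+1}H^m)$ rational points of height at most $H$, while the number of all points of such height is of order $H^{m+1}$. We take $\varepsilon=1/(2c+2)$.

(2) Take $B=\max(p,\log H)$ and fix an embedding $\bQb\subset\bC$. Let $Y$ be the union of the strict special subvarieties of $S_\bC$ of positive period dimension. For $n\ge3$ odd and $d\ge5$, this is a proper Zariski closed subset \cite[Corollary 1.6]{BKU}.

Let $s\notin Y$ be exceptional. It lies on one of at most $B^c$ geometrically irreducible varieties $Z$ with $G_{Z,s}\ne G$. Suppose that the period map is not constant on $Z$. Then $G_{Z,s}$ is nontrivial, by the theorem of the fixed part. It is also normal in the generic Mumford--Tate group of $Z$ \cite{An92}. As $G$ is almost simple, $Z$ is not Hodge generic. So $Z\subset Y$, which is a contradiction.

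The period map is therefore constant on $Z$. By Griffiths' infinitesimal Torelli theorem \cite{Gri}, $Z$ lies in a single orbit of $\PGL(n+2)$.
\end{proof}

\section{Mixed case and classical periods}\label{s:mixed}

Theorem~\ref{thm:main} applies to any admissible connection, in particular to the Kummer motives of \cite[\S9]{AF}. We spell out the case of two logarithms, whose algebraic independence is an open problem.

\begin{corollary}
For every $\delta$ there is a constant $c$ with the following property. Let $p$ be a prime and $H\ge3$. Among the pairs $(a,b)$ of multiplicatively independent rational $p$-adic units of height at most $H$, at most $(p\log H)^c$ are such that $\log_pa$ and $\log_pb$ satisfy a nonzero polynomial over $\bQ$ of degree at most $\delta$.
\end{corollary}

\begin{proof}
Consider the unipotent connection of rank three on $\mathbb G_m^2$ with horizontal section $(1,\log_px_1,\log_px_2)$. It is admissible, with $\theta=1$. Its monodromy group $\mathbb G_a^2$ acts by translating the two logarithms, so the pairs in question are exceptional. Let $Z$ be the variety which Theorem~\ref{thm:main} attaches to such a pair. It suffices to show that $Z$ is not a curve.

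If it is, then $G_{Z,s}$ has dimension one, and some nontrivial character $x_1^ix_2^j$ is constant on the geometric component through the point. The polynomial then vanishes on the line $iX_1+jX_2=\log_p(a^ib^j)$. So $\log_p(a^ib^j)$ is algebraic. By Mahler's theorem \cite{Mah} it is zero, and $a,b$ are multiplicatively dependent.
\end{proof}

\begin{remark}
The multiplicatively dependent pairs of height at most $H$ already fill a number of subtori of order $(\log H)^2$. So a bound polynomial in $\log H$ has the right shape.
\end{remark}

The proof of Theorem~\ref{thm:main} also works at an archimedean place. Fix $\bQb\subset\bC$ and a smooth projective family $X\to S$. Let $P(s)$ now be the complex period matrix of $X_s$, whose columns are a basis of rational Betti cohomology written in de Rham cohomology.

\begin{theorem}\label{thm:complex}
Let $\Omega\subset S(\bC)$ be compact and let $\delta\ge1$. There is a constant $c$ such that, for all $B\ge2$, the conclusion of Theorem~\ref{thm:main} holds for the complex periods at the algebraic points of $\Omega$ of degree and height at most $B$.
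\end{theorem}

\begin{proof}
Spread the family out, so that Proposition~\ref{prop:GM} applies. Cover $\Omega$ by finitely many polydiscs $\frac12D$ in \'etale coordinates, such that the closure of $2D$ is still a polydisc in a chart. These replace the residue classes. On each of them the period matrix is a horizontal section, and changing the Betti basis does not affect the statement. Lemmas~\ref{lem:size} and~\ref{lem:zero} are unchanged, and in Step 2 no conjugates are needed. Two changes remain.

First, we replace Lemma~\ref{lem:comp}. The polydisc $D$ is a fixed semialgebraic set. Inside it, $Z^{\rm sm}$ is given by one real equation and one strict inequality of degree $O(\Delta)$, both formed from sums of squares. Hence $Z^{\rm sm}\cap D$ has $B^{O(1)}$ connected components \cite{Mil}. The space $N_s$ is constant on each of them. So Lemma~\ref{lem:rank} holds with $B^{O(1)}$ in place of $\Delta$.

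Second, in Step 3 the functions $\langle\psi_l,F\rangle$ are bounded by $e^{O(k)}$ on $2D$ for large $k$, with an implied constant depending only on $D$. The truncation error on $D$ is $e^{O(k)}2^{-\lambda k}$. A ball in a complex seminormed space of dimension $\chi$ is covered by $(3\cdot2^{\lambda k})^{2\chi}$ balls whose radius is $2^{\lambda k}$ times smaller. So the box principle applies as soon as $R'\lambda^{\mu+1}/R_j$ is below an absolute constant, and it gives functions of size $e^{O(k)}2^{-\lambda k}$ on $Z\cap D$.

These changes alter \eqref{eq:p1} and \eqref{eq:p2} by factors $B^{O(1)}$, which are absorbed by increasing $c_2$. Step 4 then applies as before.
\end{proof}

\begin{example}
Consider the hypersurfaces of Section~\ref{s:hyp}. The period matrix of $\rH^n$ is a symplectic similitude with multiplier $(2\pi i)^{\pm n}$. At a point which is not exceptional, a $(\delta,B)$-relation holds for all similitudes with this multiplier. The multiplier is transcendental, so the relation holds for all similitudes. It is thus a consequence of Poincar\'e duality, as Grothendieck's period conjecture predicts.
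\end{example}

\end{document}
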